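\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}[defi]{Remark}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{thmm}{Theorem}
\newtheorem{coro}[thmm]{Corollary}
\newtheorem*{quest}{\underline{Question}}
\newtheorem*{set}{\underline{Setting}}
\numberwithin{equation}{section}

\newcommand{\mult}{\operatorname{mult}}
\newcommand{\eg}{\varepsilon_{\mathrm{gen}}}
\newcommand{\m}{\mathfrak m}

\title[Seshadri constants in codimension one]{On Seshadri constants in codimension one and the extension of holomorphic jets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Seshadri constants of an ample line bundle on a complex projective $n$-fold are at least $\log(n+1)/(2n^2)$ outside a closed set of codimension two. This answers a question raised by Ein, K\"uchle, and Lazarsfeld in 1995, and the codimension is optimal. The main technical result bounds the multiplicities of curves outside one proper closed subset, at all of their points, in terms of their degrees. We derive a uniform extension theorem for jets of adjoint bundles and of their direct images in codimension one.
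\end{abstract}

\maketitle

\section{{\bf Introduction}}

This paper is about the amount of positivity needed to extend jets of sections of an adjoint bundle from a point of an arbitrary divisor. Extension theorems such as those of Chi \cite{chi} and of Cao, Demailly, and Matsumura \cite{cdm} assume that the curvature of the twisting bundle dominates that of some auxiliary data defining the center. For jets at a point, and a twist by $L^m$, the least possible cost of such data is measured by a Seshadri constant \cite{dem92}. We show that in codimension one this cost is bounded in terms of the dimension alone. Throughout the paper
\begin{itemize}
\item[-] varieties are complex, reduced, and irreducible, a curve is a one-dimensional projective variety, and ``very general'' means outside a countable union of proper closed subvarieties;
\item[-] $X$ is a smooth projective variety of dimension $n\geqslant 1$, and $L$ is an ample line bundle on $X$ unless otherwise stated.
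\end{itemize}

\begin{defi}
Let $N$ be a nef line bundle on a projective variety $Y$ of positive dimension.\\
(1) {\bf (Seshadri constants)} For $x\in Y$ we put
$$
\varepsilon(N;x):=\inf_{C\ni x}\frac{N\cdot C}{\mult_xC},
$$
where $C$ runs over the curves in $Y$ through $x$.\\
(2) {\bf (Generic Seshadri constants)} $\eg(N)$ is the largest number $\sigma$ such that $\varepsilon(N;z)\geqslant\sigma$ for very general $z\in Y$.\\
(3) {\bf (Multiplicities)} $\mult_xY$ is the Hilbert--Samuel multiplicity of $\mathcal O_{Y,x}$. For a subvariety $T\subseteq Y$, $\mult_TY$ is its value at a general point of $T$.\\
(4) {\bf (Constants)} For integers $d,\mu\geqslant1$ we put
$$
\delta_d:=\frac{\log(d+1)}{2d^2},\qquad
\kappa(d,\mu):=\sup_{0<u\leqslant1}\Bigg[\bigg(\frac{u^{d-1}\big(d-(d-1)u\big)}{\mu}\bigg)^{1/d}-u\Bigg].
$$
\end{defi}

Ein, K\"uchle, and Lazarsfeld \cite{ekl} proved that $\eg(L)\geqslant 1/n$. On the other hand, examples of Miranda show that Seshadri constants can be arbitrarily small along a subvariety of codimension two \cite[Proposition 1.5]{ekl}. Whether this can happen along a divisor was left open in \cite[Remark 1.6]{ekl}. Our main theorem says that it cannot.

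\begin{thmm}\label{main}
{\bf (I)} There is a Zariski closed set $G\subsetneq X$ such that
$$
L\cdot C\geqslant\delta_n\mult_xC
$$
for every curve $C\not\subseteq G$ and \emph{every} point $x\in C$.\\
{\bf (II)} There is a Zariski closed set $Z\subseteq X$ of codimension at least two such that
$$
\varepsilon(L;x)\geqslant\delta_n\quad\text{for every }x\in X\setminus Z.
$$
\end{thmm}

The point $x$ in {\bf (I)} is allowed to lie in $G$: only the curve has to be general. The set $Z$ depends only on $(X,L)$, and it serves for all the extension problems in the next theorem.

\begin{thmm}\label{ext}
Let $f:M\to X$ be a surjective morphism from a smooth projective variety, and let $(F,h_F)$ be a line bundle on $M$ with a singular hermitian metric of semipositive curvature. Put $\mathcal G=f_*\big(K_M\otimes F\otimes\mathcal I(h_F)\big)$. For distinct points $x_1,\dots,x_r\in X\setminus Z$ and integers $s_1,\dots,s_r\geqslant0$, the restriction map
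$$
\Gamma(X,\mathcal G\otimes L^m)\longrightarrow\bigoplus_{i=1}^r\mathcal G\otimes L^m\otimes\mathcal O_X/\m_{x_i}^{s_i+1}
$$
is surjective whenever $m>1+\delta_n^{-1}\sum_i(n+s_i)$.
\end{thmm}

\begin{coro}\label{pluri}
For $f$ as above and $k\geqslant1$, the sheaf $f_*(K_M^k)\otimes L^l$ is generated by its global sections at every point of $X\setminus Z$ whenever $l\geqslant k(n/\delta_n+3)$.
\end{coro}

Taking $f=\mathrm{id}_X$, we see that jets of $K_X\otimes F\otimes L^m\otimes\mathcal I(h_F)$ extend from a general point of any prime divisor. The bound on $m$ is linear in the order of the jet, and involves neither the divisor, nor $h_F$, nor $K_X$. No linear bound of this kind holds in codimension two, even for trivial $F$ \cite[Remark 1.7]{ekl}. Corollary \ref{pluri} is the codimension one case of the conjecture of Popa and Schnell \cite{ps}, with a larger constant than the conjectured $k(n+1)$. Effective bounds were obtained at general points of $X$, or at regular values of $f$, by Dutta \cite{dut}, Deng \cite{deng}, Dutta and Murayama \cite{dm}, and Iwai \cite{iwai}. The corollary also covers the general point of each divisorial component of the discriminant.

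For $n=2$, Theorem \ref{main} is known, with a better constant, by the work of Ein and Lazarsfeld \cite{el}. They show that a curve which moves with a point of multiplicity $\mu$ has $C^2\geqslant\mu(\mu-1)$, and then apply the Hodge index theorem. In higher dimension the proof in \cite{ekl} builds chains of curves, each having its point of high multiplicity at a general point of the previous one. This breaks down when the points of high multiplicity are confined to a divisor $D$, because a curve which leaves $D$ need not meet the singular point of any other such curve. Applying \cite{ekl} to $D$ itself only controls the curves inside $D$. The later improvements of Nakamaye \cite{nak} and Balla\"y \cite{bal} concern very general points. The recent proof of Fujita's freeness conjecture \cite{oai} applies at every point, but to values of $K_X\otimes L^m$ rather than to jets.

Our results have two limitations. Theorem \ref{ext} says nothing at the points of $Z$, so it does not settle Fujita's very ampleness conjecture, even with a larger constant. Also, $\delta_n$ is smaller than the bound $1/n$ of \cite{ekl} by a factor of order $n/\log n$. The case of surfaces suggests the following

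\begin{quest}
Is there a constant $c>0$, independent of $n$, such that $\varepsilon(L;x)\geqslant c$ outside a closed set of codimension two?
\end{quest}

We now state the main technical result. It allows singular varieties, which is needed for {\bf (II)}, and it is invariant under scaling of $L$.

\begin{thmm}\label{tech}
Let $L$ be an ample line bundle on a projective variety $Y$ of dimension $d\geqslant1$, and let $0<\lambda<1$. There is a Zariski closed set $G\subsetneq Y$ such that
\begin{align}\label{tech ineq}
L\cdot C\geqslant\lambda\,\kappa(d,\mult_xY)\,\eg(L)\mult_xC
\end{align}
for every curve $C\not\subseteq G$ and every $x\in C$. Moreover,
\begin{align}\label{kappa}
\kappa(d,1)\geqslant\frac{(d+1)^{1/d}-1}{2}>\frac{\log(d+1)}{2d}
\quad\text{and}\quad
\kappa(d,\mu)\geqslant\frac1{e\mu+d}.
\end{align}
\end{thmm}

The order $1/\mu$ is optimal. Indeed, take $Y=C\times\mathbf P^{d-1}$, where $C$ has a point of multiplicity $\mu$, and let $L$ have degree one on both factors.

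\begin{coro}\label{structure}
{\bf (I)} Let $n\geqslant2$, let $N$ be a nef line bundle on $X$, and let $D$ be a prime divisor. For very general $x\in D$,
$$
\varepsilon(N;x)\geqslant\min\big\{\kappa(n,1)\,\eg(N),\ \eg(N|_D)\big\}.
$$
{\bf (II)} Let $T\subseteq X$ be a subvariety such that $\varepsilon(L;x)<\delta$ for a Zariski dense set of points $x\in T$. Then there is a subvariety $Y\supseteq T$, of some dimension $d\geqslant1$, with
$$
e\mult_TY+d\geqslant\frac1{d\delta},
$$
in which the curves satisfying $L\cdot C<\delta\mult_xC$ for some $x\in T\cap C$ are Zariski dense.
\end{coro}

By {\bf (I)}, any improvement of the bound at very general points passes to codimension one. Part {\bf (II)} says that small Seshadri constants always arise as in Miranda's examples: the responsible curves sweep out a subvariety which is very singular along the locus in question.

The proof of Theorem \ref{tech} is given in Sections \ref{scheme} and \ref{proof tech}. Suppose that a family of curves covers $Y$, and that each member $C$ has very high multiplicity at some point $x$. A section with large order at $x$ vanishes on $C$. Differentiation in the parameters of the family shows that it vanishes along $C$ to almost the same order. This step is the differentiation lemma of \cite{ekl}, and Nakamaye \cite{nak} combined it with a count of jets at $x$. We count instead at a \emph{second} point $z\in C$. Although $x$ is special, $z$ is very general in $Y$, so many jets are generated at $z$. Vanishing along $C$ then imposes more conditions at $z$ than there are jets at $x$, which is absurd. In Section \ref{scheme} we carry this out for base loci rather than for curves, which is what makes $G$ closed instead of a countable union. Section \ref{app} contains the proofs of Theorems \ref{main} and \ref{ext} and of Corollary \ref{pluri}. The deduction of the last two from a bound on Seshadri constants follows the methods of \cite{dem92,ps,deng,dm}. The four results that we quote are stated in the appendix.

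\section{{\bf A general scheme for bounding base loci in families}}\label{scheme}

We fix the following data for the whole section.

\begin{set}
Let $(Y,L,T,\delta)$ consist of
\begin{itemize}
\item[(i)] a projective variety $Y$ of dimension $d\geqslant1$ with an ample line bundle $L$,
\item[(ii)] a smooth affine locally closed subvariety $T\subseteq Y$, possibly a point, and
\item[(iii)] a real number $\delta>0$.
\end{itemize}
Let $\mathcal I$ be the ideal sheaf of $\Gamma_T=\{(x,x)\mid x\in T\}$ in $Y\times T$. We assume that
\begin{align}\label{flat}
\mathcal I^a/\mathcal I^{a+1}\text{ is locally free on }\Gamma_T\simeq T\text{ for every }a\geqslant0.
\end{align}
\end{set}

Condition (\ref{flat}) can always be achieved by shrinking $T$. This is generic freeness, applied to the finitely generated graded $\mathcal O(T)$-algebra $\bigoplus_a\mathcal I^a/\mathcal I^{a+1}$. It implies that $\mathcal O_{Y\times T}/\mathcal I^a$ is locally free over $T$. The fibre of this sheaf at $x$ is $\mathcal O_Y/\m_x^a$. Hence $\ell(a):=\dim\mathcal O_Y/\m_x^a$ and $\mu:=\mult_xY$ do not depend on $x\in T$, and
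\begin{align}\label{HS}
\ell(a)=\frac{\mu}{d!}\,a^d+O(a^{d-1}).
\end{align}

\begin{defi}
For $k\geqslant1$ and $a\geqslant0$ we put $V_k=\Gamma(Y,L^k)$ and
$$
M_{k,a}=\Gamma\big(Y\times T,\,\mathrm{pr}_1^*L^k\otimes\mathcal I^a\big)\subseteq V_k\otimes\mathcal O(T).
$$
For $x\in T$, we denote by $M_{k,a}(x)\subseteq V_k$ the image of $M_{k,a}$ under restriction to $Y\times\{x\}$. We denote by $\mathcal B\subseteq Y\times T$ the common zero set of all the elements of all the modules $M_{k,\lceil\delta k\rceil}$, $k\geqslant1$.
\end{defi}

The set $\mathcal B$ is Zariski closed. The next lemma explains its role.

\begin{lem}\label{contain}
If $x\in T$ and $C\subseteq Y$ is a curve through $x$ with $L\cdot C<\delta\mult_xC$, then $C\times\{x\}\subseteq\mathcal B$.
\end{lem}

\begin{proof}
An element $s\in M_{k,\lceil\delta k\rceil}(x)$ is a section of $L^k\otimes\m_x^{\lceil\delta k\rceil}$. On the normalization of $C$, the ideal $\m_x$ defines a divisor of degree $\mult_xC$. If $s|_C\neq0$, we would therefore get $kL\cdot C\geqslant\delta k\mult_xC$, contrary to the assumption.
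\end{proof}

The result of this section is the following.

\begin{thm}\label{meta}
Suppose that $\mathcal B$ contains a subvariety $\mathcal W$ which dominates both $Y$ and $T$ and has $\dim\mathcal W>\dim T$. Then
$$
\delta\geqslant\kappa(d,\mu)\,\eg(L).
$$
\end{thm}

The proof takes three steps.

\subsection{Choosing the two points}
The module $M_{k,a}$ is the kernel of a map from $V_k\otimes\mathcal O(T)$ to a projective module of rank $\ell(a)$. On the dense open subset of $T$ where this map has maximal rank, its kernel is a subbundle. Since $T$ is affine, this subbundle is generated by $M_{k,a}$. It follows that, for very general $x\in T$,
\begin{align}\label{codim}
\dim V_k/M_{k,a}(x)\leqslant\ell(a)\quad\text{for all }k\text{ and }a.
\end{align}
Both projections of $\mathcal W$ are dominant. By generic smoothness, a very general point $p=(z,x)\in\mathcal W$ therefore has the following properties:
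\begin{itemize}
\item[(a)] $Y$ is smooth at $z$, $\mathcal W$ is smooth at $p$, and $\mathcal W\to Y$ and $\mathcal W\to T$ are submersions at $p$;
\item[(b)] $\varepsilon(L;z)\geqslant\eg(L)$;
\item[(c)] (\ref{codim}) holds at $x$.
\end{itemize}
We fix such a point. By (a), the fibre $\mathcal W_x\subseteq Y$ is smooth at $z$, of dimension $\dim\mathcal W-\dim T\geqslant1$. We choose holomorphic coordinates $w_1,\dots,w_d$ centered at $z$ such that the $w_1$-axis lies in $\mathcal W_x$. Let $\mathcal O_z$ be the ring of holomorphic germs at $z$, and put
$$
\mathfrak p=(w_2,\dots,w_d)\subseteq\mathcal O_z,
$$
with $\mathfrak p=0$ if $d=1$. We also fix a frame of $L$ near $z$.

\subsection{Differentiating in the parameters}
The following lemma is a form of \cite[Proposition 2.3]{ekl}. We give the proof, since here $x$ may be a singular point of $Y$ and $T$ need not dominate $Y$.

\begin{lem}\label{diff}
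Let $j\geqslant1$ and $a=\lceil\delta k\rceil+j-1$. Then the germ at $z$ of every element of $M_{k,a}(x)$ lies in $\mathfrak p^j$.
\end{lem}

\begin{proof}
A vector field $\theta$ on $T$ defines a derivation of $\mathcal O_{Y\times T}$. It also acts on $\mathrm{pr}_1^*L^k$, whose transition functions are pulled back from $Y$. The Leibniz rule gives $\theta(\mathcal I^b)\subseteq\mathcal I^{b-1}$, and so $\theta M_{k,b}\subseteq M_{k,b-1}$ for every $b\geqslant1$. Let $s\in M_{k,a}$. For $0\leqslant i\leqslant j-1$ and any vector fields $\theta_1,\dots,\theta_i$ on $T$, we get $\theta_1\cdots\theta_is\in M_{k,\lceil\delta k\rceil}$. Since $\mathcal W\subseteq\mathcal B$,
\begin{align}\label{vanish}
(\theta_1\cdots\theta_is)|_{\mathcal W}=0\qquad(0\leqslant i\leqslant j-1).
\end{align}

Let $\mathcal J$ be the ideal of $\mathcal W$ and $\mathcal N$ its normal bundle near $p$, where both $\mathcal W$ and $Y\times T$ are smooth. The map $\mathcal W\to Y$ is a submersion at $p$ and $T$ is affine. Hence the vector fields on $T$ span $\mathcal N$ near $p$. Suppose that $s\in\mathcal J^i$ for some $i\leqslant j-1$. Its class in $\mathcal J^i/\mathcal J^{i+1}=\mathrm{Sym}^i\mathcal N^*$ is a symmetric $i$-linear form. Up to the factor $i!$, its value on the normal vectors defined by $\theta_1,\dots,\theta_i$ is the left side of (\ref{vanish}). So this class is zero, and $s\in\mathcal J^{i+1}$. Starting from $i=0$, we obtain $s\in\mathcal J^j$ near $p$.

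Finally, the restriction of $\mathcal J$ to $Y\times\{x\}$ vanishes on the $w_1$-axis, so it is contained in $\mathfrak p$.
\end{proof}

\subsection{Counting jets at the second point}
Fix $0<\sigma<\eg(L)$ and $0<u\leqslant1$. For large $k$ put
$$
b=\lfloor\sigma k\rfloor,\qquad j=\lceil u\sigma k\rceil,\qquad a=\lceil\delta k\rceil+j-1.
$$
By (b) and Theorem \ref{jets}, the map $V_k\to\mathcal O_z/\m_z^b$ is surjective for all large $k$. Therefore so is
$$
V_k\longrightarrow\mathcal O_z/(\mathfrak p^j+\m_z^b).
$$
By Lemma \ref{diff}, this map kills $M_{k,a}(x)$. Together with (\ref{codim}), this gives
\begin{align}\label{count}
\ell(a)\geqslant\#\big\{\alpha\in\mathbf Z_{\geqslant0}^d\ \big|\ \alpha_2+\dots+\alpha_d<j,\ \ \alpha_1+\dots+\alpha_d<b\big\}.
\end{align}
We divide by $k^d$ and let $k\to\infty$. By (\ref{HS}), the left side tends to $\mu(u\sigma+\delta)^d/d!$. For $d\geqslant2$ the right side tends to
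$$
\int_0^{u\sigma}(\sigma-t)\frac{t^{d-2}}{(d-2)!}\,dt=\frac{\sigma^d}{d!}\,u^{d-1}\big(d-(d-1)u\big).
$$
For $d=1$ it tends to $\sigma$, in agreement with the last expression. Thus
$$
\mu\,(u\sigma+\delta)^d\geqslant\sigma^du^{d-1}\big(d-(d-1)u\big).
$$
Solving for $\delta$ and taking the supremum over $u$, we get $\delta\geqslant\kappa(d,\mu)\sigma$. Letting $\sigma\to\eg(L)$ proves Theorem \ref{meta}.\qed

\section{{\bf Proof of Theorem \ref{tech}}}\label{proof tech}

We begin with the numerical estimates, which show in particular that $\kappa(d,\mu)>0$.

\begin{lem}
The inequalities (\ref{kappa}) hold.
\end{lem}

\begin{proof}
The choice $u=1/2$ gives the first inequality, and $e^t-1>t$ for $t>0$ gives the second. For the third, note that $\kappa(1,\mu)=1/\mu$. If $d\geqslant2$, put $c=1/(e\mu+d)$ and $u=(d-1)c\in(0,1)$. It is enough to show that $u^{d-1}(d-(d-1)u)\geqslant\mu(u+c)^d$. Since $u+c=dc$, this is equivalent to
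$$
d\geqslant(d-1)^2c+\mu dc\Big(\frac d{d-1}\Big)^{d-1}.
$$
The right side is less than $dc(d+e\mu)=d$.
\end{proof}

Next we treat the general points of one subvariety.

\begin{lem}\label{one stratum}
For every closed subvariety $T_0\subseteq Y$, there are a dense open subset $T^\circ\subseteq T_0$ and a closed set $G(T_0)\subsetneq Y$ such that (\ref{tech ineq}) holds whenever $x\in T^\circ\cap C$ and $C\not\subseteq G(T_0)$.
\end{lem}

\begin{proof}
Choose a smooth affine dense open subset $T\subseteq T_0$ satisfying (\ref{flat}), and let $\mu$ be the multiplicity of $Y$ at the points of $T$. Put
$$
\delta=\lambda\,\kappa(d,\mu)\,\eg(L),
$$
and form the set $\mathcal B\subseteq Y\times T$ of Section \ref{scheme}. Its finitely many irreducible components $\mathcal W$ are of three kinds:
\begin{itemize}
\item[(1)] those which do not dominate $T$;
\item[(2)] those which dominate $T$ and have $\dim\mathcal W=\dim T$;
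\item[(3)] those which dominate $T$ and have $\dim\mathcal W>\dim T$.
\end{itemize}
There is a dense open subset $T^\circ\subseteq T$ over which the components of the first two kinds have only empty or finite fibres. Since $0<\delta<\kappa(d,\mu)\eg(L)$, Theorem \ref{meta} shows that no component of the third kind dominates $Y$. Let $G(T_0)\subsetneq Y$ be the union of the closures of their images.

Suppose that $x\in T^\circ\cap C$ and that (\ref{tech ineq}) fails. By Lemma \ref{contain}, $C\times\{x\}$ lies in a component of $\mathcal B$. This component has an infinite fibre over $x$, so it is of the third kind. Hence $C\subseteq G(T_0)$.
\end{proof}

We apply Lemma \ref{one stratum} to $T_0=Y$, then to the irreducible components of $T_0\setminus T^\circ$, and so on. The dimensions decrease, so we obtain finitely many sets $T^\circ$ which cover $Y$. The union $G$ of the corresponding sets $G(T_0)$ is a proper closed subset of $Y$, and it has the required property. Theorem \ref{tech} is proved.\qed

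\begin{proof}[Proof of Corollary \ref{structure}]
{\bf (I)} For $i\geqslant2$, let $G_i\subsetneq X$ be the set given by Theorem \ref{tech} for the ample line bundle $N^i\otimes L$ and $\lambda=1-1/i$. A very general point $x\in D$ satisfies $\varepsilon(N|_D;x)\geqslant\eg(N|_D)$, and lies on no component of any $G_i$ except possibly $D$ itself. Let $C$ be a curve through such a point. If $C\subseteq D$, then $N\cdot C\geqslant\eg(N|_D)\mult_xC$. Otherwise $C\not\subseteq G_i$ for every $i$. As $\eg(N^i\otimes L)\geqslant i\,\eg(N)$, we then have
$$
N\cdot C+\frac{L\cdot C}{i}\geqslant\Big(1-\frac1i\Big)\kappa(n,1)\,\eg(N)\mult_xC,
$$
and we let $i\to\infty$.

{\bf (II)} Consider the pairs $(C,x)$ with $x\in T\cap C$ and $L\cdot C<\delta\mult_xC$. Call a closed set $S\subseteq X$ \emph{large} if the points $x$ of those pairs with $C\subseteq S$ are Zariski dense in $T$. By assumption $X$ is large. Let $Y$ be a minimal large set. Since $T$ is irreducible, some component of a large set is large, so $Y$ is irreducible. It contains $T$ and has dimension $d\geqslant1$. By minimality, the curves of our pairs which lie in $Y$ are Zariski dense in $Y$.

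Put $\mu=\mult_TY$. For $0<\lambda<1$, the set $G\subsetneq Y$ of Theorem \ref{tech} is not large. Hence there is a pair with $C\subseteq Y$, $C\not\subseteq G$, and $\mult_xY=\mu$. By (\ref{tech ineq}), (\ref{kappa}), and Theorem \ref{EKL}, we get $\delta>\lambda/(d(e\mu+d))$. Now let $\lambda\to1$.
\end{proof}

\section{{\bf Proofs of Theorems \ref{main} and \ref{ext}}}\label{app}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y\subseteq X$ be a subvariety of dimension $d\geqslant1$. By (\ref{kappa}) and Theorem \ref{EKL}, we have $\kappa(d,1)\,\eg(L|_Y)>\delta_d$. So Theorem \ref{tech}, with $\lambda$ close to $1$, gives a closed set $G_Y\subsetneq Y$ such that
\begin{align}\label{on Y}
L\cdot C\geqslant\delta_d\mult_xC\qquad\text{if }C\subseteq Y,\ C\not\subseteq G_Y,\text{ and }x\in C\cap Y_{\mathrm{reg}}.
\end{align}
The case $Y=X$ is {\bf (I)}, with $G=G_X$.

If $n=1$, then {\bf (II)} holds with $Z=\emptyset$. Let $n\geqslant2$, and let $D_1,\dots,D_q$ be the components of $G$ of dimension $n-1$. We define $Z$ to be the union of the other components of $G$, of the singular loci of the $D_i$, and of the sets $G_{D_i}$. It has codimension at least two.

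Let $x\notin Z$, and let $C$ be a curve through $x$. If $C\not\subseteq G$, we use {\bf (I)}. Otherwise $C$ lies in a component of $G$, and this component is some $D_i$ because it contains $x$. The point $x$ is a smooth point of $D_i$, and $C\not\subseteq G_{D_i}$ because $x\notin G_{D_i}$. Then (\ref{on Y}) gives $L\cdot C\geqslant\delta_{n-1}\mult_xC$. Since $\delta_{n-1}\geqslant\delta_n$, the proof is complete.
\end{proof}

\begin{rmk}
On a threefold one has $\eg(L)\geqslant1/2$ by \cite{nak}. Since $\kappa(3,1)>0.29$ and $\kappa(2,1)>0.36$, the same proof gives $\varepsilon(L;x)\geqslant1/7$ outside finitely many curves and points.
\end{rmk}

In the rest of this section, $h_0$ is a smooth metric on $L$ with positive curvature.

\begin{proof}[Proof of Theorem \ref{ext}]
Choose a rational number $0<\gamma<\delta_n$ and a number $\eta>0$ such that the numbers $c_i=(n+s_i+\eta)/\gamma$ satisfy $\sum_ic_i<m-1$.

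Let $\pi_i$ be the blowing-up of $x_i$, with exceptional divisor $E_i$. Since $\gamma<\varepsilon(L;x_i)$ by Theorem \ref{main}, the $\mathbf Q$-divisor $\pi_i^*L-\gamma E_i$ is ample. Generating sections of a sufficiently divisible multiple $k$ of it give sections $\sigma_{i\nu}$ of $L^k$. We put
$$
\psi_i=\frac1k\log\sum_\nu|\sigma_{i\nu}|^2_{h_0^k}.
$$
Then $h_0e^{-\psi_i}$ has semipositive curvature, $\psi_i$ is smooth outside $x_i$, and $\psi_i=\gamma\log|w|^2+O(1)$ in coordinates $w$ centered at $x_i$. With $\psi=\sum_ic_i\psi_i$, the metric $h_0^{m-1}e^{-\psi}$ on $L^{m-1}$ also has semipositive curvature. Put
$$
\mathcal G'=f_*\big(K_M\otimes F\otimes\mathcal I(h_Fe^{-\psi\circ f})\big)\subseteq\mathcal G.
$$
The quotient $\mathcal G/\mathcal G'$ is supported on $\{x_1,\dots,x_r\}$. Theorem \ref{KN}, applied to $F\otimes f^*L^{m-1}$, gives $H^1(X,\mathcal G'\otimes L^m)=0$. Hence $\Gamma(X,\mathcal G\otimes L^m)$ maps onto $(\mathcal G/\mathcal G')\otimes L^m$. It remains to show that
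\begin{align}\label{incl}
\mathcal G'_{x_i}\subseteq\m_{x_i}^{s_i+1}\,\mathcal G_{x_i}.
\end{align}

Put $g=w\circ f=(g_1,\dots,g_n)$. As $f$ is proper, a germ in $\mathcal G'_{x_i}$ is represented, for a small ball $B$ around $x_i$, by a section $v$ of $K_M\otimes F$ on $\Omega=f^{-1}(B)$ with
$$
\int_\Omega|v|^2_{h_F}\,|g|^{-2(n+s_i+\eta)}<\infty.
$$
The manifold $\Omega$ is weakly pseudoconvex and K\"ahler. We apply Theorem \ref{Skoda} $s_i+1$ times, with $\tau=s_i+\eta,\ s_i-1+\eta,\dots,\eta$ in turn. This yields $v=\sum_{|\alpha|=s_i+1}g^\alpha v_\alpha$, where
$$
\int_\Omega|v_\alpha|^2_{h_F}\,|g|^{-2(n-1+\eta)}<\infty.
$$
Since $|g|$ is bounded, each $v_\alpha$ is a section of $\mathcal G$ over $B$. This proves (\ref{incl}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{pluri}]
We use the argument by minimality of \cite{ps}. We may assume that $\mathcal F=f_*(K_M^k)$ is nonzero. Let $l_0\geqslant0$ be the least integer such that $\mathcal F\otimes L^l$ is generated by global sections on $X\setminus Z$ for all $l\geqslant l_0$. It exists because $L$ is ample. Let $(\sigma_\nu)$ be a basis of $\Gamma(M,K_M^k\otimes f^*L^{l_0})$. Put $t=l_0(k-1)/k$ and $l_1=\lceil t\rceil$. The line bundle $F=K_M^{k-1}\otimes f^*L^{l_1}$ carries the singular metric
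$$
h_F=\Big(\sum_\nu|\sigma_\nu|^2\Big)^{-(k-1)/k}(f^*h_0)^{l_1-t},
$$
whose curvature is semipositive.

Near a point of $X\setminus Z$, and after trivializing $L$, every section of $\mathcal F$ is a combination of the $\sigma_\nu$ with holomorphic coefficients. Its norm with respect to $h_F$ is therefore locally bounded. Hence the inclusion
$$
f_*\big(K_M\otimes F\otimes\mathcal I(h_F)\big)\subseteq\mathcal F\otimes L^{l_1}
$$
is an equality on $X\setminus Z$. By Theorem \ref{ext} with $r=1$ and $s_1=0$, and Nakayama's lemma, $\mathcal F\otimes L^l$ is generated on $X\setminus Z$ for every $l>l_1+1+n/\delta_n$. The minimality of $l_0$ now gives
$$
l_0\leqslant l_1+2+\frac n{\delta_n}<\frac{k-1}{k}\,l_0+3+\frac n{\delta_n}.
$$
Thus $l_0<k(n/\delta_n+3)$.
\end{proof}

\appendix

\section{{\bf Results quoted in the proofs}}

The proof of Theorem \ref{main} uses only the first two statements.

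\begin{thm}[{\cite[Theorem 1]{ekl}}]\label{EKL}
If $L$ is a nef and big line bundle on a projective variety of dimension $d\geqslant1$, then $\eg(L)\geqslant1/d$.
\end{thm}

\begin{thm}[{\cite[Theorem 6.4]{dem92}, \cite[Theorem 5.1.17]{laz}}]\label{jets}
Let $L$ be an ample line bundle on a projective variety $Y$, let $z$ be a smooth point of $Y$, and let $0<\sigma<\varepsilon(L;z)$. Then the map $\Gamma(Y,L^k)\to L^k\otimes\mathcal O_Y/\m_z^{\lfloor\sigma k\rfloor}$ is surjective for all large $k$.
\end{thm}

\begin{thm}[{\cite[Theorem D]{fm}}]\label{KN}
Let $f:M\to X$ be a surjective morphism of smooth projective varieties, and let $L$ be ample on $X$. Let $(F,h)$ be a line bundle on $M$ with a singular hermitian metric of semipositive curvature. Then
$$
H^i\big(X,f_*(K_M\otimes F\otimes\mathcal I(h))\otimes L\big)=0\quad\text{for all }i>0.
$$
\end{thm}

\begin{thm}[{\cite{sko}, \cite[Th\'eor\`eme 6.2]{dem82}}]\label{Skoda}
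Let $\Omega$ be a weakly pseudoconvex K\"ahler manifold, and let $(F,h)$ be a line bundle on $\Omega$ with a singular hermitian metric of semipositive curvature. Let $g=(g_1,\dots,g_n)$ be holomorphic functions which do not all vanish identically on any component of $\Omega$, and let $\tau>0$. If $v\in\Gamma(\Omega,K_\Omega\otimes F)$ and $\int_\Omega|v|_h^2|g|^{-2(n+\tau)}<\infty$, then $v=\sum_jg_jv_j$ for some $v_j\in\Gamma(\Omega,K_\Omega\otimes F)$ with $\int_\Omega|v_j|_h^2|g|^{-2(n-1+\tau)}<\infty$.
\end{thm}

\end{document}
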